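\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\rr}{{\bf r}}
\newcommand{\sv}{{\bf s}}
\newcommand{\kk}{{\bf k}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{Ladder of Mobility Edges for Two Electrons in a Two Dimensional
Random Potential with a Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that Coulomb repulsion delocalizes two electrons on the infinite
square lattice with uncorrelated site disorder and a uniform magnetic field.
At weak disorder and small flux $\alpha=1/q$ per plaquette, the spectrum
has a window in which all noninteracting states are exponentially localized.
The interaction creates in this window a ladder of dynamically delocalized
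energies, at least one for each quantized ring on which the electrons turn
around each other. For any $\gamma>0$ their number can exceed
$\alpha^{-2/3+\gamma}$. They are separated by localized states, with no
spectral gaps, and transport at these energies is carried by the pair
as a whole.
\end{abstract}

\maketitle

\section{Introduction}

Whether interactions can restore transport that disorder has suppressed is a
basic question in the theory of localization. Its simplest setting is the
problem of two interacting particles (TIP), where a pair can travel much
farther than the one-particle localization length $l_1$ \cite{dima,imry}.
In two dimensions it has been debated whether this distance can be infinite.
For contact interactions without a magnetic field a transition was reported
numerically \cite{ortuno}. Stellin and Orso later traced it to finite-size
effects, leaving the Coulomb case open \cite{stellin}.

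For Coulomb repulsion, Shepelyansky argued that the rotation of the electrons
on a ring supplies an effective third dimension \cite{dima2d}. Benenti and
Shepelyansky added a magnetic field \cite{BS}. On lattices of side at most 30
they found extended pair states, and level statistics close to those at the
three dimensional mobility edge. Their analytical estimate nevertheless gives
a finite pair localization length, $l_c\sim l_1\exp(\pi l_1^{1/3})$, and so
describes a sharp crossover. We know of no published proof that the
interaction produces a transition in their model on the infinite lattice.

Rigorous work on interacting particles in a random potential has concentrated
on localization \cite{CS,AW,FW}. For one particle in a magnetic field,
Germinet, Klein and Schenker proved dynamical delocalization near Landau
levels, also with closed gaps \cite{GKS}; see \cite{lattice} for lattice
versions. Without disorder, two repelling electrons in a Landau level form
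bound states at the Haldane pseudopotential energies \cite{haldane}, and Chern
numbers of two-body lattice bands have been computed \cite{twobody}. Such pairs
were discussed heuristically near the disordered quantum Hall transition by
Apalkov and Raikh \cite{AR}.

Here we treat the Hamiltonian of Ref.~\cite{BS} itself, with no added term and
no projection on a Landau level. At small flux and weak disorder we prove that:
(1) the interaction produces delocalization on the infinite lattice, in a part
of the spectrum where every noninteracting state is localized;
(2) there is a ladder of transitions, whose number grows like a power of
$1/\alpha$ and whose positions we determine to a vanishing fraction of their
spacing;
(3) the electrons travel only together.
The disorder is weaker than in the simulations of Ref.~\cite{BS}. The centers
of the Landau bands still carry delocalized one-particle states, but energy
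conservation excludes them from our window when $U=0$.

Section~\ref{model} defines the model and states the theorems.
Section~\ref{estimates} estimates the disorder felt by a ring.
Section~\ref{loc} gives a criterion for localization, and Section~\ref{deloc}
shows that its failure implies transport. Section~\ref{twist} shows that it
fails near every ring energy. Section~\ref{conc} contains the conclusions.

\section{The model}
\label{model}

Two spinless fermions on $\mathbb Z^2$ have the Hamiltonian
\begin{equation}
H=h\otimes1+1\otimes h+\frac{U}{|\rr_1-\rr_2|},\qquad
h=h_0+W\sum_\rr\omega_\rr|\rr\rangle\langle\rr| .
\label{ham}
\end{equation}
The $\omega_\rr$ are independent and uniform on $[-1/2,1/2]$. The operator
$h_0$ has nearest neighbor elements $-e^{\pm2\pi i\alpha y}$ along $x$ and $-1$
along $y$, so the hopping is the unit of energy. We take $\alpha=1/q$ with $q$
an integer, put $b=2\pi\alpha$, and write $H_0$ for (\ref{ham}) without
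disorder. The symbol $O(x^\infty)$ means $O(x^n)$ for every $n$.

The operator $h_0$ has $q$ bands, each with one state per magnetic cell of $q$
sites. We use the semiclassical theory of Harper's equation \cite{HS}: as
$q\to\infty$ the lowest band has width $O(\alpha^\infty)$, its bottom is
$e_0=-4+b+O(b^2)$, and the other bands lie above $e_0+3b/2$.

A configuration is a pair $X=\{\rr_1,\rr_2\}$ of distinct sites, with
separation $R(X)=|\rr_1-\rr_2|_\infty$. The distance $d(X,Y)$ is the larger of
the two electron displacements in the maximum norm, minimized over the two
matchings. In the configuration basis $H$ couples each $X$ to at most eight
neighbors, with elements of modulus one. We write
$G(Y,X;z)=\langle Y|(H-z)^{-1}|X\rangle$.

We call an energy \emph{localized} if it has a neighborhood $I$ such that, for
every $n$,
\begin{equation}
\EE\sup_{|f|\le1}|\langle Y|f(H)1_I(H)|X\rangle|\le C_n\,(1+d(X,Y))^{-n}.
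\label{dl}
\end{equation}
The spectrum in $I$ is then almost surely pure point \cite{book}. To measure
transport we start from $X_\rr=\{0,\rr\}$ and define
\begin{equation}
M_p(f,T)=\sum_{\rr\ne0}\frac1{|\rr|^4}\int_0^\infty\frac{2\,dt}{T}e^{-2t/T}
\sum_Y d(Y,X_\rr)^p\,\EE|\langle Y|e^{-itH}f(H)|X_\rr\rangle|^2 .
\end{equation}
Under (\ref{dl}) these moments are bounded in $T$ when $f$ is supported in $I$.
We call $E$ \emph{mobile} if, for every $p>0$ and every $f\in C_c^\infty$ equal
to one near $E$,
\begin{equation}
\liminf_{T\to\infty}\frac{\ln M_p(f,T)}{\ln T}\ge\frac p2-12 .
\label{mobile}
\end{equation}

Fix $0<\gamma\le1/10$. The ring energies and the intervals around them are
\begin{equation}
\epsilon_m=\frac{U\sqrt b}{2}\,\frac{\Gamma(m+1/2)}{m!},\qquad
I_m=\Big\{E:\ |E-2e_0-\epsilon_m|\le\alpha^\gamma\frac{\epsilon_m}{m}\Big\},
\qquad m=1,3,5,\dots
\end{equation}
One has $\epsilon_m\asymp U\sqrt{b/m}$ and
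$\epsilon_m-\epsilon_{m+2}\ge\epsilon_m/4m$, so the $I_m$ are disjoint for
$U>0$ and small $\alpha$. The energy window is
\begin{equation}
J=(2e_0+\epsilon_*,\,2e_0+b/2),\qquad
\epsilon_*=\max\big(2W/3,\ \alpha^{5/6-\gamma}U\big).
\end{equation}

\begin{theorem}\label{main}
There is $q_0(\gamma)$ such that the following holds for $q\ge q_0$,
$\alpha^{1/\gamma}\le W\le\alpha^3$ and $0\le U\le\alpha^3$.

(a) If $U=0$, the spectral subspace of $J$ is almost surely spanned by Slater
determinants of exponentially localized eigenfunctions of $h$.

(b) Every energy of $J$ outside the intervals $I_m$ is localized.

(c) Every interval $I_m\subset J$ contains a mobile energy.
\end{theorem}

\begin{theorem}\label{pair}
Under the same assumptions, every $E\in J$ is either localized or mobile. For
every $\kappa>0$, as $\eta\downarrow0$,
\begin{equation}
\EE|G(Y,X;E+i\eta)|^2=O(\eta^\infty)
\quad\text{if}\quad d(X,Y)\ge\eta^{-\kappa}
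\ \text{ and }\ \max(R(X),R(Y))\ge\eta^{-\kappa},
\label{together}
\end{equation}
uniformly in $X$ and $Y$.
\end{theorem}

Since $1/\eta$ plays the role of time, (\ref{together}) says that motion over a
distance $T^\kappa$ occurs only between configurations of separation less than
$T^\kappa$.

For every $U$, the interval $J_0=(2e_0+2W/3,\,2e_0+W)$ almost surely belongs
to the spectrum. Indeed, there are arbitrarily large and distant regions where
the potential is nearly equal to any given value in $[-W/2,W/2]$. Placing each
electron in such a region gives a Weyl sequence. Now take, for example,
\begin{equation}
W=\alpha^4,\qquad U=\tfrac23\,\alpha^{-5/6+\gamma}\,W .
\label{example}
\end{equation}
Then $J_0\subset J$, and the rings in $J_0$ have
$m\asymp\alpha^{-2/3+2\gamma}$. Thus $J_0$, which is completely localized at
$U=0$, contains at least $c\,\alpha^{-2/3+2\gamma}$ mobile energies separated
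by localized spectrum. Every point of $J_0$ is within
$CW\alpha^{2/3-2\gamma}$ of a mobile energy, although all but a fraction
$O(\alpha^\gamma)$ of $J_0$ is localized.

\section{Analytical Estimates}
\label{estimates}

The exponent $2/3$ has a simple origin. Rings of energy $\epsilon_m\sim W$ are
spaced by $W/m$. Each covers about $\sqrt m/\alpha$ sites, so it feels an
averaged potential of order $W\alpha^{1/2}m^{-1/4}$. This is below the spacing
when $m\ll\alpha^{-2/3}$. We now turn this estimate into an operator bound.
Constants in this Section do not depend on $\alpha$, $U$ or $W$.

Let $\LL\subset L^2(\mathbb R^2)$ be the lowest Landau level in the field $b$,
with projection $P_\LL$. Let $S$ restrict functions in $\LL$ to the lattice,
and let $S_2=S\otimes S$ on $\LL\wedge\LL$. In the symmetric gauge, with
$\sv=\rr_1-\rr_2$, every $\Psi\in\LL\wedge\LL$ has the form \cite{haldane}
\begin{equation}
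\Psi=\sum_{m\ {\rm odd}}\Phi_m\Big(\frac{\rr_1+\rr_2}2\Big)\chi_m(\sv),\qquad
|\chi_m(\sv)|^2=\frac b{4\pi}\frac{u^me^{-u}}{m!},\quad u=\frac{b|\sv|^2}4 .
\label{rings}
\end{equation}
Here $\chi_m$ has angular momentum $m$, and $\Phi_m$ lies in the lowest Landau
level of the field $2b$. If $\Pi_m$ projects on the $m$th term, the compression
of $U/|\sv|$ to $\LL\wedge\LL$ is $D=\sum_m\epsilon_m\Pi_m$.

\begin{lemma}\label{eff}
Let $F$ be a real potential on configurations with $|F|\le W$. The part of
$H_0+F$ below the energy $2e_0+b$ is unitarily equivalent to
\begin{equation}
2e_0+D+S_2^*FS_2+O(Ub^{3/2}+Wb)
\label{heff}
\end{equation}
on $\LL\wedge\LL$, with the error in operator norm. For $F=0$ the equivalence
commutes with magnetic translations.
\end{lemma}

\begin{proof}
Poisson summation and $\|P_\LL e^{i\kk\cdot\rr}P_\LL\|=e^{-k^2/4b}$ give
\begin{equation}
S^*e^{i\kk\cdot\rr}S=P_\LL e^{i\kk\cdot\rr}P_\LL+O(\alpha^\infty),
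\qquad|\kk|\le1 .
\label{poisson}
\end{equation}
In particular $S$ is nearly isometric. The same holds for a shifted lattice and
for the field $2b$.

The hopping operator is the restriction of $-2\cos p_x-2\cos p_y$, where the
kinetic momenta satisfy $p_x^2+p_y^2=b$ on $\LL$. Taylor's formula, applied to
the Gaussian kernel of $P_\LL$, bounds the kernel of $(h_0-e_0)SP_\LL$ by
$Cb^3e^{-b|\rr-\rr'|^2/8}$. Hence $\|(h_0-e_0)S\|=O(b^2)$, and
$\|(1-P)S\|=O(b)$ for the projection $P$ on the lowest band. The isometric part
$\hat S$ of $PS$ therefore equals $S+O(b)$ and commutes with magnetic
translations. It maps onto the band, because both spaces have one state per
magnetic cell.

By (\ref{rings}) and the Schwarz inequality, a normalized $\Psi$ gives to the
relative position $\sv$ a probability density at most
\begin{equation}
\sum_{m\ {\rm odd}}|\chi_m(\sv)|^2\le Cb^2|\sv|^2 .
\label{hole}
\end{equation}
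Sampling the center of mass on a shifted lattice gives the same bound for the
lattice probabilities of $S_2\Psi$. Write $v=1/|\sv|=v_1+v_2$, where $v_1$ is
obtained by a smooth Fourier cutoff supported in $|\kk|\le1$ and equal to one
near zero. The transform of $v_1$ is integrable, so by (\ref{poisson}) its
lattice and continuum compressions differ by $O(\alpha^\infty)$. The remainder
obeys $|v_2|\le C|\sv|^{-1}(1+|\sv|)^{-5}$, so by (\ref{hole}) both of its
compressions are $O(b^2)$. Thus $US_2^*vS_2=D+O(Ub^2)$. Splitting the sum over
$\sv$ at $|\sv|=b^{-1/2}$ also gives $\|vS_2\|^2\le Cb$. Replacing $S$ by
$\hat S$ therefore costs $O(Ub^{3/2})$ in the interaction and $O(Wb)$ in $F$.
The band width is less than $Wb$.

It remains to include the other bands. Put $H'=H_0+F-2e_0$ and
$P_2=P\otimes P$, and let $P'$ be the spectral projection of $H'$ below $b$.
Both $H'P_2$ and $H'P'$ are $O(U+W)$. Perturbation theory across the Landau gap
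gives a unitary $Z=1+O((U+W)/b)$, built from $P_2$ and $P'$, with $ZP_2=P'Z$.
Then
\[
P_2Z^*H'ZP_2-P_2H'P_2=P_2(Z^*-1)H'P'Z+P_2H'(Z-1)P_2=O\big((U+W)^2/b\big).
\]
This is within the stated error because $U,W\le\alpha^3$.
\end{proof}

We shall vary the disorder strength. From now on it is denoted by
$w\in[\alpha W,W]$, while $J$ stays fixed.

\begin{lemma}\label{gap}
Let $E\in J$ lie in the interior of no $I_m$. Let
$F=w(\omega_{\rr_1}+\omega_{\rr_2})$ on a finite set $\Lambda$ of
configurations, and $F=0$ elsewhere. Then
\begin{equation}
\dist(E,\spec(H_0+F))\ge\alpha W
\label{localgap}
\end{equation}
with probability at least $1-2|\Lambda|\exp(-c\alpha^{-\gamma})$. The bound
(\ref{localgap}) also holds for every potential with $|F|\le\alpha W$. The same
probability bound holds for one particle at energies in
\[
J_1=\{e\le e_0+b:\ |e-e_0|\ge W/20\}.
\]
\end{lemma}

\begin{proof}
Put $\epsilon=E-2e_0$ and
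$\mu=\max(1,U^2b/\epsilon^2)\le C\alpha^{-2/3+2\gamma}$. The levels
$\epsilon_m$ in $[\epsilon/2,2\epsilon]$ have $m\asymp\mu$ and spacings at
least $c\epsilon/\mu$. Hence
\[
\dist(\epsilon,\spec D)\ge\delta:=c\,\alpha^\gamma\epsilon/\mu .
\]
Since $\epsilon\ge2W/3$ and $U\sqrt b\le\epsilon\sqrt\mu$, we have
$Wb/\delta=O(\alpha^{1/3})$ and $Ub^{3/2}/\delta=O(\alpha^{2\gamma})$. So both
$\alpha W$ and the error in (\ref{heff}) are much smaller than $\delta$. This
proves the claim for $|F|\le\alpha W$.

Let $A=|D-\epsilon|^{-1/2}$ and $K_\rr=AS_2^*1_\Lambda n_\rr S_2A\ge0$, where
$n_\rr$ is the occupation number. Then $\sum_\rr K_\rr\le3/\delta$. Also
$S_2^*n_\rr S_2\le2\alpha\tilde n_\rr$, where $\tilde n_\rr$ is the occupation
of the normalized Gaussian orbital centered at $\rr$. Therefore
$\|K_\rr\|\le2\alpha\|\tilde n_\rr A^2\tilde n_\rr\|$.

The range of $\tilde n_\rr$ is spanned by the determinants of orbitals with
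angular momenta $0$ and $j\ge1$ about $\rr$. By rotation invariance these
diagonalize $\tilde n_\rr A^2\tilde n_\rr$. Expanding $z_1^j-z_2^j$ in powers
of $z_1\pm z_2$ gives the eigenvalues
\begin{equation}
\sum_{m\ {\rm odd}}2^{1-j}\binom jm\frac1{|\epsilon_m-\epsilon|}
\le\frac2\epsilon+\frac C{\sqrt\mu}
\Big(\frac1\delta+\frac{\mu\ln2\mu}\epsilon\Big)\le\frac{C}{\delta\sqrt\mu}.
\end{equation}
We used that the binomial weights sum to one and that each is at most
$C/\sqrt m$. The factor $\mu^{-1/2}$ is the gain from averaging around the
ring. It follows that
\begin{equation}
w^2\Big\|\sum_\rr K_\rr^2\Big\|\le\frac{CW^2\alpha}{\delta^2\sqrt\mu}
\le C\alpha^{1-2\gamma}\mu^{3/2}\le C\alpha^\gamma .
\end{equation}

The matrix Hoeffding inequality \cite{tropp} states that independent centered
Hermitian matrices $Z_i$ of dimension $N$, with $Z_i^2\le B_i^2$, satisfy
$\PP(\|\sum Z_i\|\ge t)\le2N\exp(-t^2/8\|\sum B_i^2\|)$. All $K_\rr$ act in one
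subspace of dimension at most $|\Lambda|$. With the stated probability we
therefore have $\|AS_2^*FS_2A\|\le1/2$. A Neumann series then gives
$\|(D+S_2^*FS_2-\epsilon)^{-1}\|\le2/\delta$, and Lemma~\ref{eff} gives
(\ref{localgap}).

For one particle the effective operator is $e_0+S^*FS+O(Wb)$ and the variance
is $O(W^2\alpha)$. The same inequality gives $\|S^*FS\|\le W/40$ with the
required probability.
\end{proof}

\section{TIP localization}
\label{loc}

Rare fluctuations close the gaps of Lemma~\ref{gap}. We control them by
multiscale analysis \cite{MSA}, treating close and distant electrons separately
as in Ref.~\cite{CS}. Here a length is called \emph{large} if it exceeds
$\alpha^{-C}$, where $C$ depends only on $\gamma$ and on the exponents in the
statement concerned. The estimates are uniform in
$\lambda=(w,E)\in[\alpha W,W]\times J$.

Let $\Lambda_L(X)$ be the ball of radius $L$ for the distance $d$, and let
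$H_\Lambda$ be the restriction of $H$ to $\Lambda$. We use two standard facts.
The Combes--Thomas bound \cite{book} states that, at distance $g\le1$ from the
spectrum, Green functions are at most $(2/g)e^{-cg\,d(X,Y)}$. Spectral
averaging \cite{CH}, applied to the projection $n_\rr$, states that for
$\rr\in X\in\Lambda$ the average over $\omega_\rr$ alone satisfies
\begin{equation}
\EE_{\omega_\rr}\langle X|1_I(H_\Lambda)|X\rangle\le|I|/w .
\label{wegner}
\end{equation}

We say that $X$ is \emph{$L$-regular} if every function $\psi$ obeys
\begin{equation}
|\psi(X)|\le\tfrac14\max_{\Lambda_L(X)}|\psi|
+L^{40}\max_{\Lambda_L(X)}|(H-E)\psi| .
\label{reg}
\end{equation}
This property is gauge invariant and depends only on the potential within
distance $L$ of the two electrons. If $H-E$ is changed by a complex potential
of modulus at most $L^{-40}/4$, then (\ref{reg}) persists with $1/2$ in place
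of $1/4$. For large $L$, the gap (\ref{localgap}) with $\Lambda=\Lambda_L(X)$
implies (\ref{reg}): apply the Combes--Thomas bound to
$1_{\Lambda_{L-1}(X)}\psi$.

We say that $X$ is \emph{$L$-resonant} if
$\dist(E,\spec H_{\Lambda_j(X)})<L^{-14}$ for some integer $j\le L/2$. Fix the
potential outside the square of radius $L/2$ about one electron of $X$. Every
configuration in these balls has an electron in that square. So for large $L$,
(\ref{wegner}) bounds the conditional probability:
\begin{equation}
\PP(X\text{ is $L$-resonant}\mid\text{outside})\le CL^{5-14}/w\le L^{-7}.
\label{res}
\end{equation}

Finally, $X$ is \emph{$\ell$-shielded} if, for some integer
$0\le j\le\frac12\ell\ln^4\ell$, all $Y$ with $|d(X,Y)-j|\le2\ell\ln^2\ell$ are
$\ell$-regular. These shells lie in
$\Omega_\ell(X)=\Lambda_{\ell\ln^4\ell}(X)$, which has at most $\ell^5$
elements for large $\ell$.

\begin{lemma}\label{shield}
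Let $\ell$ be large and let $X$ be $\ell$-shielded at $\lambda$, with radius
$j$. At any $(w',E')$ within $\ell^{-41}$ of $\lambda$, where $E'$ may be
complex,
\begin{equation}
|\psi(X)|\le\ell^3\,\|(H_{\Lambda_j(X)}-E')^{-1}\|
\Big(2^{-\ln^2\ell}\max|\psi|+\ell^{40}\max|(H-E')\psi|\Big),
\label{shell}
\end{equation}
with maxima over $\Lambda_{\ell^2}(X)$. In particular, for fixed $a$ and
$\ell^2\le L\le\ell^a$, the configuration $X$ is $L$-regular at $(w',E')$
unless it is $L$-resonant there.
\end{lemma}

\begin{proof}
Iterate (\ref{reg}), with the factor $1/2$, $\lfloor\ln^2\ell\rfloor$ times,
starting at distance $j+1$ from $X$. This bounds $\psi$ there by twice the
bracket in (\ref{shell}). Now solve for $\psi$ inside $\Lambda_j(X)$, using
$|\Lambda_j(X)|\le\ell^5$. The last claim follows from
$2^{-\ln^2\ell}=O(\ell^{-\infty})$ and $\ell^{43}L^{14}\le L^{40}$.
\end{proof}

Our criterion for localization at the scale $\ell$ is
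\begin{equation}
\PP(X\text{ is not $\ell$-regular})\le\ell^{-6}\quad\text{for all }X .
\label{crit}
\end{equation}
By Lemma~\ref{shield} and (\ref{res}), for large $\ell$,
\begin{equation}
\sup_X\PP(X\text{ is not $\ell$-shielded})\le\ell^{-30}
\quad\Longrightarrow\quad
\text{(\ref{crit}) holds at all scales in }[\ell^2,\ell^4].
\label{step}
\end{equation}
The conclusion extends to parameters within $\ell^{-41}$ of $\lambda$.

Call a random set of configurations \emph{sparse} if for every $n$ there is
$K$ with the following property. For large $\ell$, the probability that a given
set of at most $\ell^5$ configurations contains $K$ of its members, at mutual
distances above $20\ell$, is at most $\ell^{-n}$. A union of two sparse sets is
sparse. Suppose the irregular configurations are sparse. Then, with probability
at least $1-\ell^{-n}$, those in $\Omega_\ell(X)$ are covered by $K$ balls of
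radius $20\ell$. These exclude only $O(K\ell\ln^2\ell)$ values of $j$, so $X$
is $\ell$-shielded.

The $\ell$-resonant configurations are sparse. To see this, take $4k^2+1$
configurations at mutual distances above $20\ell$. Given at most $2k$ sites, at
most $4k^2$ of these configurations have both electrons within $\ell$ of those
sites. We can thus select $k$ configurations in succession, each with an
electron farther than $\ell$ from all electrons selected before. Successive
conditioning in (\ref{res}) and a union bound give the probability
$(\ell^5\ell^{-7})^k$.

\begin{lemma}\label{one}
Let $e\in J_1$, let $n$ be arbitrary and let $\ell$ be large. Restrict $h$ to a
square of radius $\lfloor\ell/2\rfloor$. With probability at least
$1-\ell^{-n}$, its Green function at energy $e$ from the center to every
boundary site is at most $\ell^{-n}$.
\end{lemma}

\begin{proof}
The preceding definitions and (\ref{wegner})--(\ref{step}) apply also to one
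particle. For small $\alpha$, Lemma~\ref{gap} gives (\ref{crit}) at a large
scale $\alpha^{-C}$. Regularity events at distant sites are independent, so
(\ref{crit}) makes the irregular sites sparse. By (\ref{step}) and induction,
(\ref{crit}) holds at all large scales. The center is therefore
$\ell^{1/3}$-shielded with probability at least $1-\ell^{-n-1}$. By
(\ref{wegner}), with the same probability, the square and all smaller
concentric squares have resolvent norm at most $\ell^{n+6}$. Apply
(\ref{shell}) to a column of the Green function.
\end{proof}

This proves Theorem~\ref{main}(a). Indeed, decay of the box Green function
faster than every power, in the sense of Lemma~\ref{one}, implies pure point
spectrum with exponentially decaying eigenfunctions \cite{ASFH}. If two
one-particle energies have their sum in $J$, both lie in the lowest broadened
band, below $e_0+W/2+O(\alpha^\infty)$. Each then exceeds $e_0+W/7$ and belongs
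to $J_1$.

\begin{lemma}\label{far}
(i) For every $n$ and large $\ell$, a configuration with $R(X)\ge\ell^{50}$ is
$\ell$-shielded with probability at least $1-\ell^{-n}$.

(ii) For fixed $0<\kappa\le1$, the $\ell$-irregular configurations with
$R\ge\ell^\kappa$ are sparse.
\end{lemma}

\begin{proof}
(i) Let $Y=\{{\bf y}_1,{\bf y}_2\}\in\Omega_\ell(X)$. The ball
$\Lambda=\Lambda_{\ell/2}(Y)$ is a product of two disjoint squares, and
$H_\Lambda=h'\otimes1+1\otimes h''+O(\ell^{-50})$ with $h'$ and $h''$
independent. Let $Z$ be a boundary configuration, say with ${\bf z}_1$ on the
boundary of the first square. In terms of the eigenpairs $(e_a,\phi_a)$ of
$h''$ and the Green function $g'$ of $h'$, the noninteracting Green function is
\[
G^0(Y,Z)=\sum_a\phi_a({\bf y}_2)\phi_a^*({\bf z}_2)\,
g'({\bf y}_1,{\bf z}_1;E-e_a).
\]
Condition on $h''$. If $E-e_a\in J_1$, Lemma~\ref{one} applies. Otherwise
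$|E-e_a-e_0|<W/20$, so $0.6W<e_a-e_0<b$. Such an $e_a$ is at distance at least
$W/20$ from the spectrum of $h$ on the whole lattice. Thus $\phi_a$ is an edge
state, and the Combes--Thomas bound gives
$\phi_a({\bf y}_2)=O(\ell^{-\infty})$. In this case (\ref{wegner}) bounds $g'$
by a power of $\ell$, except with an arbitrarily small polynomial probability.

With probability at least $1-\ell^{-n-1}$ we conclude that
$|G^0(Y,Z)|\le\ell^{-6}$ for all such $Y$ and $Z$. If $Y$ is not
$\ell$-resonant, the interaction changes this Green function by
$O(\ell^{28-50})$, and (\ref{reg}) follows. On this event every irregular
configuration in $\Omega_\ell(X)$ is resonant, and resonant configurations are
sparse.

(ii) Apply (i) at the scale $\ell^{\kappa/50}$. By Lemma~\ref{shield},
irregularity again forces resonance, except with an arbitrarily small polynomial
probability.
\end{proof}

The bound (\ref{together}) now follows. We may assume $\kappa\le1$. Take
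$\ell=\eta^{-\kappa/50}$, and apply (\ref{shell}) to a column of
$(H-E\mp i\eta)^{-1}$ at whichever of $X,Y$ has the larger separation. All
resolvent norms are at most $1/\eta$, and shielding fails with probability
$O(\eta^\infty)$.

Suppose that (\ref{crit}) holds at a large scale $\ell$. Configurations with
$R\le\ell$ at mutual distances above $20\ell$ involve disjoint sets of sites.
So the irregular ones among them are sparse, with the bound
$(\ell^5\ell^{-6})^K$. Together with Lemma~\ref{far}(ii), this shows that all
irregular configurations are sparse. Fix $L_0=\alpha^{-C}$ so large that this
argument with $n=30$, and (\ref{step}), apply for $\ell\ge L_0$. We call
$\lambda$ \emph{insulating} if (\ref{crit}) holds at some scale
$\ell\ge L_0$.

\begin{lemma}\label{ins}
The insulating set is relatively open. On each of its compact subsets,
(\ref{crit}) holds at all scales above a common one. It contains every $(w,E)$
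with $E$ in the interior of no $I_m$. If $(W,E)$ is insulating, then $E$ is
localized.
\end{lemma}

\begin{proof}
Iterating (\ref{step}) gives (\ref{crit}) at all scales above $\ell^2$, in a
neighborhood of $\lambda$. This proves the first two claims. The third is
Lemma~\ref{gap} at the scale $L_0$, since
$2(2L_0+1)^4\exp(-c\alpha^{-\gamma})\le L_0^{-6}$ for $q\ge q_0(\gamma)$.

For the last claim we use the usual two-box argument \cite{MSA,chul}. Take a
compact interval $I$ of insulating energies around $E$, and let
$d(X,Y)=10\ell^2$. Fix $n$ and let $\ell\to\infty$. With probability at least
$1-\ell^{-n}$, both $X$ and $Y$ are $\ell$-shielded at all points of a grid of
mesh $\ell^{-41}$ in $I$. One of the four electrons is at distance at least
$d(X,Y)$ from both electrons of the other configuration. Apply (\ref{wegner})
to the potential near it. With probability at least $1-\ell^{-n}$, the spectra
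of $H_{\Lambda_j(X)}$ and $H_{\Lambda_{j'}(Y)}$ are at least $2\ell^{-n-30}$
apart for all $j,j'\le\ell^2$.

On these events, consider an orthonormal eigenbasis $\psi_a$ of $H$ restricted
to a much larger finite set. If $\psi_a$ has energy in $I$, then (\ref{shell})
gives $|\psi_a(Z)|\le O(\ell^{-\infty})\max_{\Lambda_{\ell^2}(Z)}|\psi_a|$ for
$Z=X$ or for $Z=Y$. Since $\sum_a|\psi_a(Z)\psi_a(Z')|\le1$ for all $Z,Z'$, the
sum of $|\psi_a(X)\psi_a(Y)|$ over these states is $O(\ell^{-\infty})$. The
total variation of a spectral measure on an open interval is lower
semicontinuous in the infinite volume limit. This gives (\ref{dl}).
\end{proof}

Theorem~\ref{main}(b) is proved.

\section{TIP delocalization}
\label{deloc}

We next show that slow transport implies the criterion (\ref{crit}), following
the strategy of Germinet and Klein \cite{GK}. By (\ref{together}), only
configurations of small separation have to be counted. Constants may now depend
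on the parameters of the model.

\begin{lemma}\label{move}
Suppose that $(W,E)$ is not insulating, and let $1/4\le\sigma<1/2$. For every
sufficiently small $\eta$, with $B=\eta^{-\sigma}$, there is $X$ with
$R(X)\le B$ such that
\begin{equation}
\sum_{Y:\,d(X,Y)\ge B}\EE|G(Y,X;E+i\eta)|^2\ge\eta^4 .
\label{reach}
\end{equation}
Consequently $E$ is mobile.
\end{lemma}

\begin{proof}
Suppose that for some very small $\eta$ no such $X$ exists. Put
$\kappa=(1-2\sigma)/6$ and $\rho=\eta^{-\kappa}$, and fix an integer
$k\ge1/\kappa$. For $0\le j\le k$, let $\Delta_j$ consist of the configurations
with both electrons within $3(j+1)B$ of a given site and with
$R\le3(j+1)\rho$. Then $|\Delta_k|\le CB^2\rho^2=C\eta^{4\kappa-1}$.

Let $X\in\Delta_j$, and let $Y$ be either end of a bond leaving $\Delta_{j+1}$.
Either $d(X,Y)\ge B$, or both $d(X,Y)$ and $R(Y)$ are at least $\rho$. Our
supposition and (\ref{together}) bound the mean of $\sum|G(Y,X)|^2$, taken over
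all such $j,X,Y$, by $\eta^3$. So this sum is at most $\eta^2$ with probability
at least $1-\eta$. Moreover, (\ref{wegner}) gives for the Hilbert--Schmidt norm
\[
\EE\|\eta(H-E-i\eta)^{-1}1_{\Delta_k}\|_{\rm HS}^2
=\eta\sum_{X\in\Delta_k}\EE\,{\rm Im}\,G(X,X)
\le\frac{\pi\eta|\Delta_k|}W=O(\eta^{4\kappa}).
\]
This norm is thus at most $\eta^\kappa$ with probability
$1-O(\eta^{2\kappa})$.

On these events, apply $(H-E+i\eta)^{-1}$ to the identity
\[
(H-E+i\eta)1_{\Delta_{j+1}}\psi=i\eta1_{\Delta_{j+1}}\psi
+[H,1_{\Delta_{j+1}}]\psi+1_{\Delta_{j+1}}(H-E)\psi .
\]
With maxima over $\Delta_k$ and its neighbors, we obtain
\[
\|1_{\Delta_j}\psi\|\le\eta^\kappa\|1_{\Delta_{j+1}}\psi\|
+\eta^{1/2}\max|\psi|+\eta^{-3/2}\max|(H-E)\psi| .
\]
After $k$ iterations, every configuration in $\Delta_0$ satisfies (\ref{reg})
at the scale $\ell=10(k+1)B$.

The event that all of $\Delta_0$ is $\ell$-regular therefore has probability
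$1-O(\eta^{2\kappa})$. It depends only on sites within $2\ell$ of the center.
The configurations with $R\le\rho$ in any $\Omega_\ell(X)$ are covered by
$O(\ln^8\ell)$ translates of $\Delta_0$. By independence, $K$ irregular ones at
mutual distances above $20\ell$ occur with probability at most
$(C\eta^{2\kappa}\ln^8\ell)^K$. Those with $R\ge\rho\ge\ell^\kappa$ are
controlled by Lemma~\ref{far}(ii). For a large fixed $K$ the hypothesis of
(\ref{step}) follows, so $(W,E)$ is insulating. This contradiction proves
(\ref{reach}).

By a magnetic translation we may take $X=X_\rr$, whose weight in $M_p$ is at
least $c\eta^2$. For $|E'-E|\le\eta^5$ the resolvent changes by at most
$\eta^3$ in norm. The operator $(1-f(H))(H-E'-i\eta)^{-1}$ is a function of $H$
with uniformly bounded derivatives, so its kernel decays faster than any power.
Hence (\ref{reach}) holds for $f(H)(H-E'-i\eta)^{-1}$, with $\eta^4/2$ on the
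right. Plancherel's identity in time, with $T=1/\eta$, gives
\[
M_p(f,T)\ge c\,\eta^2\cdot\eta\cdot\eta^5\cdot\eta^4B^p=c\,T^{\sigma p-12}.
\]
Letting $\sigma\uparrow1/2$ proves (\ref{mobile}).
\end{proof}

Lemmas~\ref{ins} and \ref{move} complete the proof of Theorem~\ref{pair}.

\section{Sensitivity to Boundary Conditions}
\label{twist}

It remains to show that each $I_m=[E_-,E_+]\subset J$ contains an energy that
is not insulating. Put the system on a torus of side $N$, a multiple of $q$,
with the shortest distance in the Coulomb term. Impose boundary phases
$\varphi=(\varphi_1,\varphi_2)$ on each electron. A group of levels that stays
separated from the others for all $\varphi$ defines a vector bundle over the
torus of phases, and hence a Chern number. We make quantitative the principle
that localized states do not contribute to this number \cite{NTW}.

First let the disorder strength be at most $\alpha W$, possibly zero, and let
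$N\to\infty$. At the energies $E_\pm$, every configuration satisfies
(\ref{reg}) at the scale $L_0$, with the factor $1/2$. For $R\le N/4$ this is
the deterministic part of Lemma~\ref{gap}. For $R>N/4$ the interaction is
$O(1/N)$, and we use that lemma with $U=0$. The same holds within $L_0^{-41}$
of $E_\pm$. Evaluating (\ref{reg}) at the maximum of an eigenfunction shows
that
\begin{equation}
\dist(E_\pm,\spec H(\varphi))\ge L_0^{-41}
\label{open}
\end{equation}
for all $\varphi$ and all realizations.

\begin{lemma}\label{chern}
Without disorder and for sufficiently large $N$, the levels in $I_m$ have a
nonzero Chern number.
\end{lemma}

\begin{proof}
Consider first $H_0$ on the infinite lattice. The error in (\ref{heff}) is much
smaller than the distance from $E_\pm-2e_0$ to $\spec D$. So the spectral
projection for $I_m$ is equivalent to $\Pi_m$, by a map commuting with magnetic
translations. By (\ref{rings}) it has two states per cell $1\times q$, and it
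defines a Bloch bundle of rank two.

We now use the argument of Dana, Avron and Zak \cite{DAZ}. The unit magnetic
translations $T_x,T_y$ of the pair commute up to $e^{\pm4\pi i\alpha}$. Label
the fibers by $T_x=e^{ik_1}$ and $T_y^q=e^{ik_2}$. Then $T_y$ maps the fiber at
$\kk$ to that at $\kk'=(k_1\pm4\pi\alpha,k_2)$. If the Chern number $c_m$ of
the bundle were zero, its determinant would have a continuous unit section $s$,
with $T_ys(\kk)=g(\kk)s(\kk')$ and $|g|=1$. The product of $g$ over $q$
successive shifts equals $e^{2ik_2}$. All $q$ factors have the same winding
number in $k_2$, so $q$ would divide 2. Hence $c_m\ne0$. Enlarging the cell to
$N\times N$ does not change $c_m$.

In the region $R<N/2-1$, the torus Hamiltonian with phases $\varphi$ coincides
with the Bloch Hamiltonian of the enlarged cell with phases $2\varphi$. For
both operators, comparison with $U=0$ gives (\ref{reg}), with the factor $1/2$,
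for all $E\in I_m$ once $R$ exceeds a constant independent of $N$. Their
eigenfunctions with energies in $I_m$ therefore decay exponentially in $R$. Cut
them off at $R=N/3$ and apply the spectral projection of the other operator.
There are gaps at $E_\pm$ and the ranks are at most $N^4$, so this map is
isometric up to $O(e^{-cN})$, in either direction. It is continuous and
periodic in $\varphi$. The two bundles are thus isomorphic, and the Chern
number on the torus is $\pm4c_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(c)]
Suppose that $(W,E)$ is insulating for every $E\in I_m$. By Lemma~\ref{ins},
the whole path
\[
(\alpha W,E_-)\to(W,E_-)\to(W,E_+)\to(\alpha W,E_+)
\]
is insulating, and (\ref{crit}) holds along it at all scales above a common
one. Let $N\to\infty$ and define $\ell$ by $N=\ell\ln^4\ell$. The torus has at
most $\ell^5$ configurations.

The $\ell$-irregular configurations are sparse on the torus too. For $R\le\ell$
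their neighborhoods are the same as in the plane. The proof of Lemma~\ref{far}
uses only small squares and the smallness of the interaction. Regularity does
not depend on $\varphi$, since the phases can be moved away from any two such
squares. Choose a grid of mesh $\ell^{-41}$ on the path. Sparseness with $n=50$
and a union bound give a realization for which, at every grid point, the
irregular configurations are covered by $K$ balls of radius $20\ell$. Here $K$
does not depend on $N$. Fix this realization.

Take any point $(w,E)$ of the path and the nearest grid point. There are a
vertical and a horizontal line at distance at least $N/5K$ from the $2K$
electron positions at the centers of the balls. Move the boundary phases to
these lines. This gauge transformation is periodic in $\varphi$, so it
preserves Chern numbers. Consider a normalized eigenfunction of $H(\varphi)$
with energy within $\ell^{-41}$ of $E$. Iterating (\ref{reg})
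$\lfloor\ln^2\ell\rfloor$ times shows that it is $O(\ell^{-\infty})$ whenever
an electron is next to one of the lines. It is therefore an eigenfunction of
every $H(\varphi')$ up to an error $O(\ell^{-\infty})$.

Call $E'$ \emph{admissible} if $|E'-E|<\ell^{-42}$ and
$\dist(E',\spec H(\varphi))>\ell^{-48}$ for all $\varphi$. Admissible energies
exist, because there are at most $\ell^5$ levels and those near $E$ move only
by $O(\ell^{-\infty})$. Let $\mathcal C(w,E)$ be the Chern number of all levels
below an admissible $E'$.

This number does not depend on $E'$. Indeed, let $Q(\varphi)$ be the spectral
projection between two admissible energies. The approximate eigenfunction
property gives $\|(1-Q(\varphi'))Q(\varphi)\|=O(\ell^{-\infty})$ for all
$\varphi,\varphi'$. Hence $\|Q(\varphi)-Q(0)\|<1$, and the bundle of $Q$ is
trivial. An admissible energy remains admissible under small changes of
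$(w,E)$. So $\mathcal C$ is locally constant, and
\[
\mathcal C(\alpha W,E_-)=\mathcal C(\alpha W,E_+).
\]
By (\ref{open}), the energies $E_\pm$ are themselves admissible at the ends of
the path, and they stay in gaps as the disorder is switched off. The clean
levels in $I_m$ would then have Chern number zero, contrary to
Lemma~\ref{chern}. So some $E\in I_m$ is not insulating, and it is mobile by
Lemma~\ref{move}.
\end{proof}

\section{Conclusions}
\label{conc}

In a magnetic field, Coulomb repulsion produces true delocalization transitions
in a spectral window that is completely localized without it. The carriers are
rings, as proposed in Refs.~\cite{dima2d,BS}. In the example (\ref{example})
their size $2\sqrt{m/b}\asymp\alpha^{-5/6+\gamma}$ is much larger than the
magnetic length. Each ring level has a nonzero Chern number. An estimate based
only on the number of effective planes does not include this invariant, and so
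gives a finite localization length where we find a divergence.

Theorem~\ref{pair} also applies at stronger disorder. If the conclusion of
Lemma~\ref{one} holds uniformly at all one-particle energies, then the proof
goes through at every $E$ for any fixed $U$, $W>0$ and $\alpha$. By
(\ref{reach}), the Green function at an energy that is not localized cannot be
cut off exponentially at the length $\eta^{-1/3}$, as scaling at a three
dimensional mobility edge would require. Such scaling can therefore hold only
at intermediate lengths.

We have not determined whether mobile energies exist at the parameters of
Ref.~\cite{BS}, where the Landau levels are mixed by disorder. Our results also
leave open whether each $I_m$ contains a single mobile energy, and what the
level statistics are at such an energy.

\end{document}
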